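\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\der}{{\rm d}}
\newcommand{\dz}{\wedge}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\eb}{\bar{\eth}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Twisting type $N$ vacuum spacetimes without singular lines}
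\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are nonflat Ricci flat spacetimes of Petrov type
$N$ which, during a finite interval of retarded time, have a smooth
null infinity over the whole sphere of directions. This answers the old
question whether a diverging type $N$ wave must be singular in some
direction, as it is in the absence of twist and in the linear
approximation. The Einstein equations say that the news function is a CR
function on the 3-dimensional CR manifold of rays. Their linearization
contains a nonsolvable operator of Lewy type. We show that the
curvature restores solvability, and we obtain exact solutions from
formal ones by the Nash--Moser theorem.
\vskip5pt\centerline{\small\textbf{MSC classification}: 83C20, 83C30, 83C35, 32V05, 35H10}
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{CR structures over the sphere of directions}
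Let $\bbS^2$ be the unit sphere, with its metric written as
$2\mu\bar\mu$. Here $\mu$ is a local $(1,0)$-form, given up to a phase.
The real connection form $\varpi$ satisfies
$$\der\mu=-i\varpi\dz\mu,\qquad \der\varpi=-i\mu\dz\bar\mu.$$
A quantity $f$ has \emph{spin} $s$ if $f\mu^s$ is a section of $K^s$,
where $K$ is the canonical bundle of $\bbS^2$. Its covariant derivative is
$$\nabla f=\der f-is\varpi f=(\eth f)\mu+(\eb f)\bar\mu .$$
We have $\nabla\mu=0$ and $\nabla^2f=-sf\mu\dz\bar\mu$.

Now let $M=\bbS^2\times I$, where $I$ is an interval with coordinate
$u$. A smooth function $L$ of spin $1$ on $M$ defines the real 1-form
$$\lambda=\der u+L\mu+\bar L\bar\mu ,$$
and the pair $(\lambda,\mu)$ is a \emph{CR structure} on $M$. On $M$ we have
$$\nabla f=(\partial f)\mu+(\db f)\bar\mu+f_u\lambda,\qquad
\partial=\eth-L\partial_u,\quad \db=\eb-\bar L\partial_u .$$
The solutions of $\db f=0$ are the \emph{CR functions} of the given spin. Since
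$$\lambda\dz\der\lambda=2i\Sigma\,\lambda\dz\mu\dz\bar\mu,\qquad
\Sigma=\im\partial\bar L,$$
the structure is \emph{strictly pseudoconvex} where $\Sigma\neq0$.

\subsection{Lifts to spacetimes of type $N$}
From $L$ we form the quantities
\begin{equation}\label{defs}
\sigma=\partial L,\qquad \eta=\sigma_u,\qquad \Psi=\eta_u,\qquad
\cE=\db\eta,\qquad m=\db^2\sigma .
\end{equation}
The first three have spin $2$. On $\mathcal M=\bbR\times M$, with
coordinate $r$ along $\bbR$, we consider the metric
\begin{equation}\label{met}
g=2(\theta^1\theta^2-\theta^3\theta^4),
\end{equation}
where
\begin{align*}
\theta^1&=\bar\theta^2=r\mu+\nabla\bar L-\bar\sigma\bar\mu
   =(r+\partial\bar L)\mu+\bar L_u\lambda,\\
\theta^3&=\lambda,\\
\theta^4&=\der r+\der u-\tfrac12\lambda+(\db\sigma)\mu+(\partial\bar\sigma)\bar\mu .
\end{align*}
The $r$-lines, called \emph{rays}, form a shearfree congruence of null
geodesics, which is \emph{twisting} where $\Sigma\ne0$. Suppose that
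\begin{equation}\label{ein}
\db\eta=0,\qquad \im m=0 .
\end{equation}
Then $g$ is Ricci flat, and it has Petrov type $N$ wherever $\Psi\neq0$.
These are the classical equations for diverging type $N$ vacuum fields
\cite{Kerr,DKS}, \cite[Chapter 29]{ES}, in the gauge where the metric on
the sphere is round. Up to conventions, $u$ is the retarded time, $\sigma$
is the asymptotic shear and $\eta$ is the news.

Our starting point is the way Hill, Lewandowski and Nurowski
\cite{HLN} read such equations. They showed that the Einstein equations
supply CR functions on the space of rays. The first one comes from the
connection form $\Gamma_{24}$; here it is a holomorphic coordinate
$\zeta$ on $\bbS^2$. In type $N$ there is a second one, here $\eta$, and
it is independent of $\zeta$ exactly where the curvature is nonzero.
They used this to embed $M$ locally in $\bbC^2$. We use the
independence of the two functions for a different purpose, namely to solve
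(\ref{ein}) around an entire sphere.

\subsection{The problem of singular lines}
The leading part of a gravitational wave far from a bounded source has
type $N$. It is therefore natural to look for exact type $N$ waves which
are regular in all directions.

\begin{definition}
A vacuum spacetime with a shearfree congruence of null geodesics has
\emph{no singular lines} if it has a smooth null conformal boundary
$\bbS^2\times I$, with generators $\{x\}\times I$, to which the
congruence extends smoothly and transversally.
\end{definition}

Suppose that the rays are orthogonal to a family of spheres. These spheres are then
complex curves in $M$, and $\eta$ is a holomorphic quadratic
differential on each of them. Hence $\eta=0$. This is why the type $N$
waves of Robinson and Trautman \cite{RT} are singular along lines that
extend to infinity. It has long been asked whether twist can remove
these lines.

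The only explicit twisting type $N$ vacuum solution known is that of
Hauser \cite{Hauser}, and it is not asymptotically flat. Stephani
\cite{Ste} proved that singular lines are unavoidable in the linear
approximation, and suggested that type $N$ fields cannot describe
radiation outside a bounded source. The obstruction acts on each single
sphere: at $L=0$ the first equation (\ref{ein}) linearizes to $\eb\eta=0$.
Finley, Pleba\'nski and Przanowski \cite{FPP} proposed that regular
solutions appear at third order of perturbation theory. Bi\v c\'ak and
Pravda \cite{BP} then found that these approximate solutions are also
singular at large distances; see also \cite{Mac}.

The complex geometry of the type $N$ equations was studied by Sommers
\cite{So}. CR methods have since produced local solutions with a
cosmological constant \cite{Nu,ZF}, and the results of \cite{HLN} have
been generalized in \cite{TC}. The asymptotics of algebraically special
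fields are treated in \cite{Mason}. As far as we know, there has been
neither an exact nonflat type $N$ vacuum solution without singular lines nor a
proof that none exists.

\section{Existence theorems}
Throughout, smooth means $C^\infty$. Our main result is that singular
lines can be avoided.

\begin{theorem}\label{main}
There is a smooth Ricci flat Lorentzian metric $g$ on
$\bbR\times M$, where $M=\bbS^2\times(-1,1)$, with the following properties.
\begin{itemize}
\item[(i)] The lines $\bbR\times\{x\}$ are complete null geodesics. They
form a shearfree congruence which is twisting at every point.
\item[(ii)] The Weyl tensor vanishes on finitely many 2-dimensional
surfaces. Everywhere else it has type $N$, with principal direction tangent to
the congruence.
\item[(iii)] There are no singular lines. A rescaling of $g$ extends
to a smooth Lorentzian metric on $\bbS^1\times M$, and the added copy of
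$M$ is a null conformal boundary for both ends of the rays.
\end{itemize}
\end{theorem}

The zeros in (ii) are forced by topology, because $\Psi$ is a section of the
nontrivial bundle $K^2$. The metric is smooth along them.

Theorem \ref{main} follows from a more general statement, which shows
that such metrics are plentiful. Let $S$ denote the sphere $\{u=0\}$.

\begin{definition}\label{formal}
A smooth function $L_*$ of spin $1$ on $\bbS^2\times\bbR$ is a
\emph{nondegenerate formal solution} if
\begin{itemize}
\item $\cE$ vanishes to infinite order along $S$, and $\im m=0$ on $S$,
\item $\Sigma>0$ on $S$,
\item the restriction of $\Psi$ to $S$ has only nondegenerate zeros.
\end{itemize}
\end{definition}

\begin{theorem}\label{approx}
Nondegenerate formal solutions exist. If $L_*$ is one of them, then for
every $k$ and every $\epsilon>0$ there is a smooth $L$, with
$\|L-L_*\|_{C^k(\bbS^2\times[-1,1])}<\epsilon$, which satisfies the
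Einstein equations (\ref{ein}) in a neighborhood of $S$.
\end{theorem}

Our solutions occupy a finite interval of retarded time, and we do not
construct a source for them. The next statement shows that they cannot be
continued to waves of this form which die out in both the past and the future.

\begin{proposition}\label{burst}
Let $L$ satisfy (\ref{ein}) on $\bbS^2\times\bbR$. If $LL_u$ is bounded
and $\eta\to0$ uniformly as $u\to\pm\infty$, then $\eta\equiv0$ and $g$
is flat.
\end{proposition}

The examples are far from the familiar congruences. The contact
distribution $\ker\lambda$ projects isomorphically onto ${\rm T}\bbS^2$, so its
Euler number on $S$ is $\pm2$. By Eliashberg's inequality \cite{El} it is
overtwisted. Also $L$ cannot be small in $C^1$ with $LL_u$ negligible
against $\Sigma$, since $\im\eth\bar L$ has mean zero on $S$.

\section{The Einstein equations and the second CR function}
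\subsection{The lifted spacetime}\label{lift}
We first verify the properties of (\ref{met}) that we need. Assume that $\Sigma\neq0$.
Then $r+\partial\bar L$ never vanishes, so the $\theta^i$ form a coframe
for all $r\in\bbR$. The metric does not depend on the phase of $\mu$.

The commutator $[\partial_u,\db]=-\bar L_u\partial_u$ gives
\begin{equation}\label{comm}
(\db f)_u=(\db-\bar L_u)f_u .
\end{equation}
In particular $(\db\sigma)_u=\cE-\bar L_u\eta$. Put
$\pi=\frac12\mu+\bar\eta\bar\mu$. Using
$\nabla^2\bar L=\bar L\mu\dz\bar\mu$ and
$\theta^1\dz\mu=\bar L_u\lambda\dz\mu$, we find
\begin{align*}
\nabla\theta^1&=\theta^4\dz\mu-\theta^3\dz\pi,\\
\der\theta^3&=\theta^1\dz\bar\mu+\theta^2\dz\mu,\\
\der\theta^4&=-\theta^1\dz\bar\pi-\theta^2\dz\pi
 +(\bar m-m)\mu\dz\bar\mu+\lambda\dz(\cE\mu+\bar\cE\bar\mu).
\end{align*}
Suppose that (\ref{ein}) holds. Then these are the equations
$\der\theta^i+\Gamma^i{}_j\dz\theta^j=0$ for the skew matrix of 1-forms
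$$\Gamma_{21}=i\varpi,\qquad\Gamma_{34}=0,\qquad
\Gamma_{24}=\bar\Gamma_{14}=\mu,\qquad\Gamma_{23}=\bar\Gamma_{13}=-\pi,$$
where indices are lowered with $g_{12}=1$, $g_{34}=-1$. So this is the
Levi-Civita connection. Its curvature forms are
\begin{align*}
\Omega_{21}&=i\der\varpi-\mu\dz\bar\pi-\pi\dz\bar\mu=0,&
\Omega_{43}&=\bar\mu\dz\pi+\mu\dz\bar\pi=0,\\
\Omega_{24}&=\nabla\mu=0,&
\Omega_{13}&=-\nabla\bar\pi=\frac{\Psi}{r+\partial\bar L}\,\theta^1\dz\theta^3,
\end{align*}
and their conjugates. Thus the Riemann tensor is a multiple of
$(\theta^1\dz\theta^3)^{\otimes2}$ plus its conjugate. Since
$g^{11}=g^{13}=g^{33}=0$, it is tracefree. Where $\Psi\ne0$ it has type $N$ with
principal direction $\partial_r$.

All the connection forms annihilate $\partial_r$. Hence the rays are geodesics
with affine parameter $r$. They are shearfree, because $g$ restricts to
$2|r+\partial\bar L|^2\mu\bar\mu$ on $\ker\lambda$.

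Finally we compactify the rays, as in \cite{HLN}. Write
$\theta^1=r\mu+\alpha$ and $\theta^4=\der r+\nu$, where $\alpha,\nu$ are
forms on $M$, and put $r=\tan\frac\phi2$. Then
$$\cos^2\tfrac\phi2\;g=2\,\big|\sin\tfrac\phi2\,\mu+\cos\tfrac\phi2\,\alpha\big|^2
-\lambda\big(\der\phi+2\cos^2\tfrac\phi2\;\nu\big).$$
This is smooth and $2\pi$-periodic in $\phi$. At $\phi=\pm\pi$, where
$\cos\frac\phi2$ has simple zeros, it equals the Lorentzian form
$2\mu\bar\mu-\lambda\,\der\phi$. The boundary is null, with generators
$\partial_u$, and $\partial_\phi$ is transversal to it. We have proved the following.

\begin{proposition}\label{plift}
If $L$ satisfies (\ref{ein}) and $\Sigma\neq0$ on $M=\bbS^2\times I$, then $g$
is a Ricci flat Lorentzian metric on $\bbR\times M$ with properties
(i) and (iii) of Theorem \ref{main}. Its curvature vanishes where
$\Psi=0$ and has type $N$ elsewhere.
\end{proposition}

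We record four identities which hold for every $L$:
\begin{gather}
\eta=\eth L_u-LL_{uu}-L_u^2,\qquad
\Psi=\eth L_{uu}-LL_{uuu}-3L_uL_{uu},\label{etapsi}\\
m=\eb^2\sigma-(\eb-\bar L_u)(\bar L\eta)-\bar L\cE,\label{mass}\\
m_u=(\db-2\bar L_u)\cE-|\eta|^2.\label{loss}
\end{gather}
The first two come from differentiating $\sigma=\eth L-LL_u$. For
(\ref{mass}) write $m=\eb(\db\sigma)-\bar L(\db\sigma)_u$ and
$\db\sigma=\eb\sigma-\bar L\eta$. For (\ref{loss}) note that
(\ref{comm}) gives $m_u=(\db-\bar L_u)(\cE-\bar L_u\eta)$ and
$\bar\eta=(\db-\bar L_u)\bar L_u$.

By (\ref{loss}), if $\cE=0$ then $\im m$ does not depend on $u$. So the
second Einstein equation is a \emph{constraint}, which needs to be imposed only on $S$.

If $\cE=0$, integration of (\ref{mass}) and (\ref{loss}) over the sphere gives
$$\frac{\der}{\der u}\int_{\bbS^2}\bar L\bar L_u\eta=-\int_{\bbS^2}|\eta|^2 .$$
This is a form of the classical mass loss formula of Trautman and Bondi.
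Integrating it over $u\in\bbR$ proves Proposition \ref{burst}.

\subsection{Formal solutions along a sphere}\label{sform}
By (\ref{etapsi}),
\begin{equation}\label{ck}
\cE=\eb\eta-\bar L\Psi=|L|^2L_{uuu}+\dots,
\end{equation}
where the omitted terms have order at most three and contain at most two
$u$-derivatives of $L$. So $S$ is noncharacteristic where $L\neq0$. There we may
prescribe $L$, $L_u$ and $\eta$ on $S$, and the equation $\cE=0$ determines
the whole Taylor series of $L$ in $u$. However $L$ has spin $1$, so it must vanish
somewhere on $S$. We will place its zeros at the two poles and use exact
solutions near them.

On $S$ put $w=\bar L\eta$ and introduce the real 1-forms
$$\beta=2{\rm Re}(L\mu),\qquad \gamma=2{\rm Re}(L_u\mu),\qquad
\omega=2{\rm Re}(w\mu).$$
Write $\der_\gamma=\der-\gamma\dz{}$. The twist is given by
\begin{equation}\label{tw}
2i\Sigma\,\mu\dz\bar\mu=\der\beta+\gamma\dz\beta .
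\end{equation}
By (\ref{mass}) the constraint is $\im(\eb-\bar L_u)w=\im\eb^2\sigma$, that is,
\begin{equation}\label{con}
\der_\gamma\omega=2\,\der\,{\rm Re}\big((\eb\sigma)\mu\big),\qquad\sigma=\eth L-LL_u .
\end{equation}
Where $L\ne0$, equation (\ref{ck}) gives
\begin{equation}\label{psiw}
\bar L^2\Psi=(\eb-\bar L_u)w-\bar\sigma w/\bar L .
\end{equation}

\begin{lemma}\label{dg}
Let $\gamma$ be a real 1-form and $\Xi$ a real 2-form on a connected surface $W$.
\begin{itemize}
\item[(a)] A 1-jet of $\omega$ which satisfies $\der_\gamma\omega=\Xi$ at
a point $p$ extends to a solution near $p$. If $\gamma$ and $\Xi$ are real analytic,
the solution can be taken real analytic.
\item[(b)] If $\der\gamma\not\equiv0$ and $\Xi$ has compact support, then
there is a solution with compact support.
\end{itemize}
\end{lemma}
\begin{proof}
In coordinates $(x,y)$ we have
$\der_\gamma(v\,\der y)=(v_x-\gamma(\partial_x)v)\,\der x\dz\der y$.

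For (a), center the coordinates at $p$ and take a polynomial form with the given jet.
Correct it by $v\,\der y$, where $v$ solves the resulting ordinary
differential equation with $v=0$ on $x=0$. The error vanishes at $p$,
so the 1-jet of $v$ at $p$ is zero.

For (b), let $W_0=\{\der\gamma\neq0\}$. On functions
$\der_\gamma^2f=-f\der\gamma$. So if $\Xi$ is supported in $W_0$ we take
$\omega=-\der_\gamma(\Xi/\der\gamma)$. In general, a partition of unity
reduces the problem to $\Xi$ supported very near a point $p\notin W_0$. Choose a
coordinate rectangle whose $x$-axis runs through $p$ and then into $W_0$. Solve
$\der_\gamma(v\,\der y)=\Xi$ with $v=0$ to the left of the support of $\Xi$.
Then $v$ is supported in a thin strip. Cut it off by a function of $x$
where the strip lies in $W_0$. The remaining error is supported in $W_0$.
\end{proof}

The construction has four steps.
\begin{itemize}
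\item \emph{Exact solutions at the poles.} Near the north pole $p$ of $S$ choose
analytic data $L\neq0$ and $L_u$ with $\Sigma(p)>0$. By Lemma
\ref{dg}(a) and (\ref{psiw}) there is an analytic solution of (\ref{con})
with $\Psi(p)\ne0$, since the real part of $(\eb-\bar L_u)w$ at $p$ is free. The
Cauchy--Kowalewska theorem and (\ref{loss}) give a solution of
(\ref{ein}) near $p$.

Now replace $u$ by $u-f$, where $f$ is a real function on the sphere with $f(p)=0$. The
operators $\partial,\db,\partial_u$ and the quantities
$\Sigma,\eta,\Psi$ do not change. The quantities $L,\sigma,m$ change by
$\eth f$, $\eth^2f$ and the real function $\eb^2\eth^2f$. So we again have a
solution, and we can arrange that
$$L(p)=0,\qquad 0<|\sigma(p)|<\Sigma(p).$$
Then $|\eth L|<|\eb L|$ at $p$, so $\beta$ has a nondegenerate zero of
index $+1$. A rotation gives such a solution at the south pole. Fix
small closed discs around the poles on which $\Sigma>0$,
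$\sigma\neq0$ and $\Psi\ne0$, and on which $L$ vanishes only at the centers. Let
$W\subset S$ be the complementary open annulus. All data below agree with these two
solutions in a neighborhood of the discs.

\item \emph{The twist.} The two indices add up to the Euler
characteristic of the sphere. So $\beta$ extends over $W$ without zeros. By
(\ref{tw}), the condition $\Sigma>0$ defines a nonempty open convex set
of values of $\gamma$ at each point of $W$. We extend $\gamma$ by a
partition of unity so that $\Sigma>0$ on $S$. After a small perturbation of
$L_u$ in $W$ we may also assume that $\der\gamma\not\equiv0$ on $W$, and that
$\sigma=\eth L-LL_u$ has finitely many zeros.

\item \emph{The constraint.} We extend $\omega$ arbitrarily over $W$. The
error in (\ref{con}) has compact support in $W$, and we remove it by Lemma
\ref{dg}(b).

\item \emph{The zeros of $\Psi$.} We may still add to $\omega$ any
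solution of $\der_\gamma\omega'=0$ with compact support in $W$. Every germ of a solution at a
point $q\in W$ comes from one of these: cut it off, and apply Lemma
\ref{dg}(b) on $W\setminus\{q\}$. By Lemma \ref{dg}(a) and (\ref{psiw}),
the resulting changes of $\Psi(q)$ span at least a real line. They span
$\bbC$ if $\sigma(q)\neq0$. We first make a small change so that $\Psi\neq0$ at the
zeros of $\sigma$. The zero set of $\Psi$ is then a compact subset of
$W\cap\{\sigma\ne0\}$, and finitely many of our changes span $\bbC$ at every point near it. By
Sard's theorem, a small generic combination of them makes all zeros of $\Psi$
nondegenerate.
\end{itemize}

On $W$ we define the Taylor series of $L$ in $u$ by (\ref{ck}), and near the
discs we take the series of the exact solutions. The two agree on the overlap. Borel's
lemma gives a smooth $L_*$ with this series. Thus we have:

\begin{proposition}\label{pform}
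There is a nondegenerate formal solution.
\end{proposition}

\subsection{The linearized equations}
From now on $L_*$ is any nondegenerate formal solution. We may assume that it
has compact support.

At a zero of $\Psi$ on $S$ we have $\db\Psi=\cE_u=0$ by (\ref{comm}). If
also $\partial\Psi=0$ there, then $|\eth\Psi|=|L\Psi_u|=|\eb\Psi|$, and
the zero is degenerate. Put $M_t=\bbS^2\times(-t,t)$. It follows that for some $\delta>0$
\begin{equation}\label{nd}
\Sigma>0\quad\text{and}\quad|\Psi|+|\partial\Psi|>0\qquad\text{on }\overline{M}_{4\delta}.
\end{equation}
We write $\|\cdot\|_{s,t}$ for the norm of the Sobolev space $H^s(M_t)$, with $s$ an integer.

It is convenient to express the constraint through an average in $u$.
Fix a real $\chi\in C_0^\infty(-\delta,\delta)$ with $\int\chi=1$. Let
$$\kappa(u)=H(u)-\int_{-\infty}^u\chi,$$
where $H$ is the Heaviside function. Then $\kappa$ is supported in
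$(-\delta,\delta)$, and $m|_S=\int(\chi m-\kappa m_u)\der u$. For a smooth
$f$ of spin $1$ which vanishes to infinite order on $S$, we define a function on $\bbS^2$ by
$$\cG(L,f)=\int\big(\chi m-\kappa\,(\db-2\bar L_u)f\big)\,\der u .$$
Note that $\kappa f$ and $\kappa f_u$ are smooth. By (\ref{loss}),
\begin{equation}\label{avg}
\cE(L)=f\ \text{ on }M_\delta\quad\Longrightarrow\quad \im\cG(L,f)=\im m|_S .
\end{equation}
We put $f_*=\cE(L_*)$.

Let $T=\partial_u$ and $Z=\partial-L_u$. With respect to the product
measure, the formal adjoint of $Z$ is exactly $Z^*=-\db$. If $L$ is varied
by $l$, then $\sigma$ varies by $\tau=Zl$, $\eta$ varies by $n=T\tau$, and $\cE$ varies by
\begin{equation}\label{lin}
\db n-\Psi\bar l=-Z^*TZl-\Psi\bar l .
\end{equation}
Accordingly, for $U=(l,\tau,n)$ we define
$$\bP U=\Big(Zl-\tau,\ \ T\tau-n,\ \ \db n-\Psi\bar l,\ \
\eb^2\!\!\int\!\chi\tau\,\der u+\!\int\!\cK(l,n)\,\der u\Big),$$
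where the last entry is the variation of $\cG$. By (\ref{mass}), $\cK$ is a real-linear
differential operator of first order. Its coefficients are smooth, are
supported in a fixed compact subset of $M_\delta$, and are polynomial in
$\chi$, $\kappa f$, $\kappa f_u$ and the derivatives of $L$ and $\bar L$. The variation of
$(\cE-f,\cG)$ caused by a variation $f'$ of $f$ is recorded by
$$\bQ f'=-\Big(0,\ 0,\ f',\ \int\kappa\,(\db-2\bar L_u)f'\,\der u\Big).$$

\begin{remark}
If $\Psi\equiv0$, the operator (\ref{lin}) has the left factor $\db$. It is then
not locally solvable, by the phenomenon of Lewy and H\"ormander
\cite{Lewy,Ho}. Everything will depend on the term $\Psi\bar l$, whose coefficient
measures the independence of the CR functions $\zeta$ and $\eta$. That
a term of order zero can restore solvability to an operator of this kind
was discovered by Stein \cite{Stein}; for estimates with a large loss of derivatives see also
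\cite{Kohn}. In our case the term is antilinear, and its coefficient must
have zeros.
\end{remark}

\subsubsection{A microlocal estimate}
To treat $\bP$ and its adjoint together, we consider the differential operator
\begin{equation}\label{sys}
\bA(l,\tau,n,\psi)=\big(Zl-\tau+k_1\psi,\ \ T\tau-n+k_2\psi,\ \
Z^*n-a\bar l+k_3\psi,\ \ T\psi\big).
\end{equation}
Here $a=\pm\Psi$, $\psi$ is an auxiliary vector valued unknown, and
the $k_j$ are smooth real-linear bundle maps. We denote by $\bc$ the collection of all
coefficients of $\bA$, $\bP$ and $\db-2\bar L_u$, and by $|\bc|_p$ its $C^p$ norm on
$\overline M_{4\delta}$. Its value at $(L_*,f_*)$ is $\bc_*$. We assume that
$\bc$ is close to $\bc_*$ in $C^d$, where $d\geq30$ is a large fixed integer.

We work in a chart $V\subset\bbR^3$ in which the spin bundles are unitarily
trivialized, $u$ is a coordinate, and the measure is the Lebesgue measure. There
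$Z$ is the sum of a complex vector field $X$ and a function. Put $z(x,\xi)=\xi(X)$.

We use the standard semiclassical calculus \cite{Zw}, with small parameter
$h$. If $\cU\subset V\times(\bbR^3\setminus0)$ is open, we say that
$v=O(h^k)$ \emph{on} $\cU$ if $\|Bv\|\le Ch^k$ for every operator
$B=b(x,hD)$ with $b\in C_0^\infty(\cU)$. Here $\|\cdot\|$ is the $L^2$ norm.

The next proof uses the composition formula, elliptic inversion and
G\aa rding's inequality a fixed number of times, with remainders of a fixed
order. Its constants therefore depend only on the cutoff functions and on a
fixed number of derivatives of $\bc$. We take $d$ larger than this number.
In particular $d$ does not depend on the cutoff functions.

\begin{lemma}\label{micro}
Let $\cU$ be invariant under $\xi\mapsto-\xi$. Suppose that
$U=(l,\tau,n,\psi)$ satisfies $\|U\|\le1$, and that $\bA U=O(h^{10})$ on $\cU$.
Then $l$ and $n$ are $O(h)$ on $\cU$.
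\end{lemma}
\begin{proof}
Where $z\neq0$ the operators $hZ$ and $hZ^*$ are elliptic, and the claim
follows from the first and third entries of (\ref{sys}).

At a point with $z=0$ we have $\xi_u\ne0$. The symbol of $h[X,\bar X]$ is
real and odd in $\xi$, and it is nonzero at this point because $\Sigma\neq0$. So we may assume
that $\cU=\cU_+\cup(-\cU_+)$, where on $\cU_+$ this symbol is positive and
$\xi_u$ has a fixed sign. By (\ref{nd}) we may also assume that on $V$ either
$|a|$, or ${\rm Re}(e^{i\alpha}Xa)$ for some constant $\alpha$, has a positive lower bound. A finite conic
cover with these properties, chosen for $\bc_*$, serves for all nearby
$\bc$.

Since $hT$ is elliptic on $\cU$, we have $\psi=O(h^{10})$. Complex
conjugation exchanges $\cU_+$ and $-\cU_+$. Thus on $\cU_+$, modulo $O(h^{10})$,
\begin{align}
Zl&=\tau,& T\tau&=n,& Z^*n&=a\bar l,\label{plus}\\
\bar Z\bar l&=\bar\tau,& T\bar\tau&=\bar n,& \bar Z^*\bar n&=\bar al .\label{minus}
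\end{align}
All orders below refer to $\cU_+$.

Integration by parts gives
$$\|Xy\|^2-\|\bar Xy\|^2=\ip{[X,\bar X]y}{y}+O\big((\|Xy\|+\|\bar Xy\|)\|y\|\big).$$
For $y=Bv$ the first term on the right is comparable to
$h^{-1}\|y\|^2$. Hence, up to negligible errors,
\begin{equation}\label{sub}
\|y\|\le Ch^{1/2}\|Xy\|,\qquad \|Xy\|\le C\big(\|\bar Xy\|+h^{-1/2}\|y\|\big).
\end{equation}
The commutator $[X,B]$ has order zero, so we obtain two rules.
\begin{itemize}
\item[(A)] If $Zv$ or $\bar Z^*v$ is $O(h^j)$, then $v=O(h^{j+1/2})$.
\item[(B)] If $v=O(h^j)$ and $\bar Xv=O(h^{j-1/2})$, then $Xv=O(h^{j-1/2})$.
\end{itemize}
For (A), note that both operators have principal part $\pm X$. So
$v=O(h^i)$ implies $v=O(h^{j+1/2}+h^{i+1/2})$, and we iterate.

Consider the statement
\begin{equation}\label{hk}
a\bar l=O(h^k),\qquad \bar l=O(h^{k-1/2}).
\end{equation}
It holds for $k=0$. We assume it for some $k\le\frac32$ and prove it for
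$k+\frac1{16}$.

\emph{Step 1.} Suppose that $\tau=O(h^j)$. Then $l=O(h^{j+1/2})$ by (A), and
$n=O(h^{j-1})$. By (\ref{plus}),
$$\ip{Ba\bar l}{Bl}=\ip{Bn}{B\tau}+O(h^{2j-1/2})
=\ip{TB\tau}{B\tau}+O(h^{2j-1/2}).$$
Since $\xi_u$ has a fixed sign, this gives
\begin{equation}\label{en}
\|B\tau\|^2\le Ch\,|\ip{Ba\bar l}{Bl}|+O(h^{2j+1/2}).
\end{equation}
By (\ref{sub}) we have $\|Bl\|\le Ch^{1/2}\|B\tau\|+O(h^{j+1})$. Inserting this
and (\ref{hk}) in (\ref{en}), we get $\tau=O(h^{k+3/2}+h^{j+1/4})$.
We start from $j=0$ and iterate, and we arrive at
$$\tau=O(h^{k+3/2}),\qquad l=O(h^{k+2}),\qquad n=O(h^{k+1/2}).$$

\emph{Step 2.} Now (\ref{minus}) and (A) give
$$\bar n=O(h^{k+5/2}),\qquad \bar Z\bar l=O(h^{k+7/2}).$$
Hence $\bar X\bar l$ and $\bar X(a\bar l)$ are $O(h^{k-1/2})$. By (B),
\begin{equation}\label{xl}
X\bar l=O(h^{k-1}),\qquad X(a\bar l)=O(h^{k-1/2}).
\end{equation}

\emph{Step 3.} We estimate the product in (\ref{en}) a second time, now by
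means of (\ref{minus}). The Poisson bracket $\{\bar z,z\}$ does not vanish
on $\cU_+$. Given a real $b_0\in C_0^\infty(\cU_+)$, we use the real symbol
$$b=b_0+b_1z+\bar b_1\bar z,\qquad b_1=-\{\bar z,b_0\}/\{\bar z,z\}.$$
It equals $1$ on any open set where $b_0=1$, so such symbols are enough to test orders.
It satisfies
$\{\bar z,b\}=\{\bar z,b_1\}z+\{\bar z,\bar b_1\}\bar z$. Therefore
$$[\bar Z,B^*B]=h(E_1X+E_2\bar X+E_3),$$
where the $E_i$ have order zero and are microlocalized in $\cU_+$. By Step 2 we get
$\bar ZB^*B\bar l=O(h^k)$. Commuting $a$ or $\bar a$ with $B$ gains a
factor $h$. Hence
\begin{align*}
\ip{Ba\bar l}{Bl}&=\ip{B\bar l}{B\bar al}+O(h^{2k+5/2})\\
&=\ip{\bar ZB^*B\bar l}{\bar n}+O(h^{2k+5/2})=O(h^{2k+5/2}).
\end{align*}
Now (\ref{en}) with $j=k+\frac32$ gives $\tau=O(h^{k+7/4})$. So
$n=O(h^{k+3/4})$.

\emph{Step 4.} By (\ref{plus}) and (\ref{xl}),
$$\|Ba\bar l\|^2=\ip{n}{ZB^*Ba\bar l}+O(h^{10})=O(h^{2k+1/4}).$$
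Thus $a\bar l=O(h^{k+1/8})$. If $a$ has no zeros, the same bound holds for
$\bar l$. In the other case put $y=B\bar l$. Then
$$\ip{(Xa)y}{y}=\ip{ay}{X^*y}-\ip{Xy}{\bar ay}.$$
Here $\|\bar ay\|=\|ay\|=O(h^{k+1/8})$, while $\|Xy\|$ and $\|X^*y\|$ are
$O(h^{k-1})$. Since ${\rm Re}(e^{i\alpha}Xa)$ has a positive lower bound, we get
$\|y\|^2=O(h^{2k-7/8})$. In both cases (\ref{hk}) holds with
$k+\frac1{16}$ in place of $k$.

After $24$ repetitions we have (\ref{hk}) with $k=\frac32$. By Steps 1 and 2,
all of $l,\bar l,n,\bar n$ are then $O(h)$ on $\cU_+$. This is the assertion.
\end{proof}

\subsubsection{Regularity}
We now convert the lemma into estimates which are linear in the high
derivatives of the coefficients.

\begin{proposition}\label{reg}
Let $t<t'\le4\delta$, $N\ge0$ and $s\ge-N$. If $U=(l,\tau,n,\psi)$ belongs to $H^s(M_{t'})$
and $\bA U\in H^{s+10}(M_{t'})$, then $l,n\in H^{s+1}(M_t)$ and
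\begin{equation}\label{tame}
\|(l,n)\|_{s+1,t}\le C\big(\|U\|_{s,t'}+\|\bA U\|_{s+10,t'}
+|\bc|_{s+N+15}\|U\|_{-N,t'}\big).
\end{equation}
The constant depends on $s,N,t,t'$. It is uniform for $\bc$ in a
$C^d$ neighborhood of $\bc_*$ which does not depend on these numbers.
\end{proposition}
\begin{proof}
Take cutoff functions $\vartheta_0,\vartheta_1,\vartheta_2$ supported in a
chart of $M_{t'}$, and even functions
$\varphi_0,\varphi_1,\varphi_2\in C_0^\infty(\bbR^3\setminus0)$. In both
triples let each function equal $1$ near the support of the preceding one.
Let $\varphi_0=1$ for $1\le|\xi|\le2$, and write $\Delta_i=\varphi_i(hD)$. By
homogeneity, Lemma \ref{micro} says that for any $U'=(l',\tau',n',\psi')\in L^2$
$$\|\Delta_0\vartheta_0(l',n')\|\le Ch\|U'\|+Ch^{-9}\|\Delta_1\vartheta_1\bA U'\| .$$
We apply this to $U'=\Delta_2\vartheta_2U$. First,
$\|\Delta_0\vartheta_0(U'-U)\|=O(h^\infty)\|\vartheta_2U\|_s$, with constants
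which do not involve $\bc$. Next,
$$\Delta_1\vartheta_1\bA U'=\Delta_1\vartheta_1\bA U
-\Delta_1\vartheta_1\bA(1-\Delta_2)\vartheta_2U .$$
In the last term the output frequency $\xi$ and the input frequency
$\xi'$ satisfy $|\xi\pm\xi'|\ge c(h^{-1}+|\xi'|)$. The Fourier transforms of the
coefficients of $\vartheta_1\bA$ are bounded by
$C_p|\bc|_p(1+|\xi|)^{-p}$. By the Cauchy--Schwarz inequality, for $p\ge N+3$ the norm of
this term is at most $C_p|\bc|_p\,h^{p-N-4}\|\vartheta_2U\|_{-N}$.

We take $p=s+N+15$, multiply the resulting inequality by $h^{-s-1}$, and sum the
squares over all small $h=2^{-j}$. The remaining low frequencies are controlled by
$\|U\|_{s,t'}$. A partition of unity gives (\ref{tame}).
\end{proof}

\subsubsection{Solvability}
We next show that the cokernel of $\bP$ is finite dimensional, and that it
can be removed by changing $f$ \emph{away from} $S$.

\begin{proposition}\label{solve}
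There are functions $f_1,\dots,f_q\in C_0^\infty(M_{3\delta}\setminus S)$ of spin $1$, and a
$C^d$ neighborhood of $\bc_*$, with the following property. Let $\bc$ lie in this
neighborhood, and let $F=(F_1,\dots,F_4)$ be smooth, with $F_1,F_2,F_3$ defined on
$\overline M_{3\delta}$ and $F_4$ on $\bbS^2$. Then the equation
\begin{equation}\label{peq}
\bP U+\sum_i y_i\bQ f_i=F
\end{equation}
has a solution $U\in C^\infty(M_{3\delta})$, $y\in\bbR^q$, depending linearly on $F$, such that
\begin{equation}\label{pest}
\|U\|_{s,\delta}+|y|\le C_s\big(\|F\|_{s+10}+|\bc|_{s+15}\|F\|_{10}\big),\qquad s\ge0 .
\end{equation}
\end{proposition}
\begin{proof}
We use the real $L^2$ products. Let $\mathbf v=(v_1,v_2,v_3,e)$, where the $v_j$
are supported in $\overline M_{3\delta}$ and $e$ is a complex function on $\bbS^2$.
Put $\|\mathbf v\|_s=\sum\|v_j\|_s+\|e\|_{s+2}$. The adjoint of $\bP$ is
$$\bP^*\mathbf v=\big(Z^*v_1-\Psi\bar v_3+\cK_1^*e,\ \
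-v_1-Tv_2+\chi\eth^2e,\ \ -v_2-Zv_3+\cK_2^*e\big),$$
where $\cK(l,n)=\cK_1l+\cK_2n$. Up to order and signs, these are the first three entries of
(\ref{sys}), with $(l,\tau,n)=(v_3,-v_2,v_1)$, $a=\Psi$, and $\psi$ the
2-jet of $e$. Clearly $T\psi=0$.

Proposition \ref{reg} gains one derivative for $v_1$ and $v_3$. Integrating
the second entry of $\bP^*\mathbf v$ over all $u$ expresses $\eth^2e$ through that entry and $v_1$.
Since $\eth^2$ is elliptic, we gain one derivative for $e$. Integrating the same
entry from $-4\delta$ to $u$ does the same for $v_2$. Thus for $s\geq0$
\begin{equation}\label{adj}
\|\mathbf v\|_{s+1}\le C\big(\|\mathbf v\|_s+\|\bP^*\mathbf v\|_{s+10}\big)
\end{equation}
whenever the right side is finite. For $s=0$ the constant is uniform in
$\bc$. It follows that the space $\mathcal N$ of solutions of
$\bP^*\mathbf v=0$ at $\bc=\bc_*$, with $\|\mathbf v\|_0<\infty$, is finite dimensional and
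consists of smooth elements.

Suppose that $\mathbf v\in\mathcal N$ is orthogonal to $\bQ f'$ for all
$f'\in C_0^\infty(M_{3\delta}\setminus S)$. Then on $M_{3\delta}\setminus S$
$$v_3=(Z+2L_u)(\kappa e)=\kappa\,(\eth e+L_ue)+\chi Le .$$
The function $v_3$ is smooth across $S$, whereas $\kappa$ jumps there. So
$\eth e+L_ue$ vanishes to infinite order along $S$. Hence
$e\,\partial_u^jL=0$ on $S$ for all $j\ge2$. By (\ref{etapsi}), $\Psi$
vanishes on the open subset $\{e\ne0\}$ of $S$. The zeros of $\Psi$ on $S$
are isolated, so $e=0$. Then $v_3=0$, and $\bP^*\mathbf v=0$ gives
$v_2=0$ and $v_1=0$.

We can therefore choose $f_1,\dots,f_q$ so that no nonzero element of $\mathcal N$ is
orthogonal to all the $\bQ f_i$. We claim that for $\bc$ near $\bc_*$ and
smooth $\mathbf v$
$$\|\mathbf v\|_0\le C\Big(\|\bP^*\mathbf v\|_{10}+\sum_i|\ip{\mathbf v}{\bQ f_i}|\Big).$$
Otherwise there are $\bc_j\to\bc_*$ in $C^d$ and $\mathbf v_j$ with
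$\|\mathbf v_j\|_0=1$, for which the expression in parentheses tends to zero. By
(\ref{adj}) and Rellich's theorem a subsequence converges to a nonzero
element of $\mathcal N$ orthogonal to all the $\bQ f_i$. This is a contradiction.

By duality, (\ref{peq}) has a distributional solution with
$\|U\|_{-10,3\delta}+|y|\le C\|F\|_0$. The solution of least norm depends
linearly on $F$.

It remains to prove regularity. The first three entries of $\bP$ have the
form (\ref{sys}) with $a=-\Psi$ and $\psi=0$, up to a sign. So
(\ref{tame}) applies to $l$ and $n$. The fourth entry is an elliptic equation of second order
for $\tau_0=\int\chi\tau\,\der u$, in which only first derivatives of
$l,n$ occur. Further, $\tau=\tau_0+J(T\tau)$, where $J$ assigns to a function its
primitive in $u$ with zero $\chi$-average. The operator $J$ is bounded on every
$H^s(M_t)$ with $t\geq\delta$. So $\tau$ also gains one derivative.

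We use this first with $N=10$ and $s=-10,\dots,-1$, on a decreasing sequence
of sets $M_t$. Only norms of $\bc$ bounded by $|\bc|_d$ occur, and we get
$\|U\|_{0,t}\le C\|F\|_{10}$ for any fixed $t<3\delta$. Then we take $N=0$. For $s\ge0$ we
use the product estimate $\|cv\|_s\le C(|c|_0\|v\|_s+|c|_s\|v\|_0)$ on the
term $\cK(l,n)$, and obtain
$$\|U\|_{s+1,t}\le C\big(\|U\|_{s,t'}+\|F\|_{s+10}+|\bc|_{s+15}\|F\|_{10}\big),
\qquad\delta\le t<t'<3\delta .$$
Induction on $s$ gives the smoothness of $U$ and (\ref{pest}).
\end{proof}

\subsection{From formal solutions to exact ones}
We use the Nash--Moser theorem in the form proved by Saint Raymond \cite{SR}.

\begin{theorem}\label{nm}
Let $E_s$ and $F_s$ be scales of Sobolev spaces, with smoothing operators on
$E_s$. Let $\Phi:E_\infty\to F_\infty$ be twice differentiable, and let
$x_0\in E_\infty$. Suppose that there are an integer $p>0$ and constants
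$\rho>0$, $C_s$ such that the following hold for $\|x-x_0\|_{3p}<\rho$ and $s\ge p$:
\begin{itemize}
\item $\|\Phi(x)\|_s\le C_s(1+\|x\|_{s+p})$,
\item $\Phi'(x)$ and $\Phi''(x)$ have norm at most $C_p$ as a linear and a
bilinear map from $E_{3p}$ to $F_{2p}$,
\item $\Phi'(x)$ has a right inverse $R(x):F_\infty\to E_\infty$ with
$$\|R(x)F\|_s\le C_s\big(\|F\|_{s+p}+\|x\|_{s+p}\|F\|_{2p}\big).$$
\end{itemize}
If $\|\Phi(x_0)\|_{2p}$ is less than a positive number which depends only on
$x_0$, $p$, $\rho$ and the $C_s$, then $\Phi$ has a zero $x\in E_\infty$ with
$\|x-x_0\|_{3p}\le\rho$.
\end{theorem}

We cut off the error of the formal solution near $S$. This is a standard
way of passing from infinite order solutions to local ones; see
\cite[Section 2.3]{Gr}.

Let $\vartheta\in C_0^\infty(\bbR)$ equal $1$ near $0$, and put
$f^\varepsilon=(1-\vartheta(u/\varepsilon))f_*$. Since $f_*$ vanishes to
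infinite order on $S$, we have $f^\varepsilon\to f_*$ and
$\kappa f^\varepsilon\to\kappa f_*$ in $C^\infty$ as $\varepsilon\to0$. Take
$$E_s=H^s(\bbS^2\times\bbR)\times\bbR^q,\qquad
F_s=H^s(M_\delta)\times H^s(\bbS^2),\qquad x_0=(L_*,0),$$
where the first factors consist of functions of spin $1$. Define
$$\Phi_\varepsilon(L,y)=\big(\cE(L)-f,\ \cG(L,f)-\cG(L_*,f_*)\big),\qquad
f=f^\varepsilon+\sum_iy_if_i .$$

We check the hypotheses of Theorem \ref{nm} for large $p$ and small
$\rho$, uniformly for small $\varepsilon$. The first two follow from
the usual product estimates, because $\Phi_\varepsilon$ is polynomial in $y$ and in
the derivatives of $L$ and $\bar L$ up to order three. For the third, note that the coefficients $\bc$ at $(L,f)$ lie
in the neighborhood given by Proposition \ref{solve}, and that
$|\bc|_{s+15}\le C_s(1+\|L\|_{s+p})$. Given $(F_3,F_4)\in F_\infty$, we extend
$F_3$ to $M_{3\delta}$ by a linear extension operator bounded on all
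$H^s$, $s\geq0$, and solve (\ref{peq}) with $F_1=F_2=0$. Then $\tau=Zl$ and $n=TZl$, so $(l,y)$
solves the linearized equation. We restrict $l$ to $M_\delta$ and extend it to
$\bbS^2\times\bbR$ in the same way. By (\ref{pest}) this is the required right inverse.

As $\varepsilon\to0$ we have $\Phi_\varepsilon(x_0)\to0$ in every norm. So
$\Phi_\varepsilon$ has a smooth zero $(L,y)$ for small $\varepsilon$. Then
$\cE(L)=f$ on $M_\delta$, and $f$ vanishes on $M_{\delta'}$ for some
$\delta'>0$. Applying (\ref{avg}) to $L$ and to $L_*$, we get
$$\im m(L)|_S=\im\cG(L,f)=\im\cG(L_*,f_*)=\im m(L_*)|_S=0 .$$
By (\ref{loss}), both Einstein equations hold on $M_{\delta'}$. Since $p$ may be taken
arbitrarily large and $\rho$ arbitrarily small, $L$ is as close to $L_*$ in $C^k$
as we wish. Together with Proposition \ref{pform} this proves Theorem
\ref{approx}.

To obtain Theorem \ref{main}, take $L$ close to $L_*$ in $C^4$ and decrease
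$\delta'$. Then $\Sigma>0$ on $M_{\delta'}$. By the implicit function theorem, the zero set of
$\Psi$ in $M_{\delta'}$ consists of finitely many curves transversal to
the spheres $u={\rm const}$. The substitution
$$L(x,u)\longmapsto L(x,\delta'u)/\delta'$$
preserves (\ref{ein}) and these properties, and gives a solution on
$\bbS^2\times(-1,1)$. Proposition \ref{plift} now yields Theorem
\ref{main}.

\begin{thebibliography}{99}
\bibitem{BP} J. Bi\v c\'ak, V. Pravda, Curvature invariants in type-$N$
spacetimes, \emph{Class. Quantum Grav.} {\bf 15} (1998), 1539.
\bibitem{DKS} G. C. Debney, R. P. Kerr, A. Schild, Solutions of the
Einstein and Einstein--Maxwell equations, \emph{J. Math. Phys.} {\bf 10} (1969), 1842.
\bibitem{El} Y. Eliashberg, Contact 3-manifolds twenty years since
J. Martinet's work, \emph{Ann. Inst. Fourier} {\bf 42} (1992), 165.
\bibitem{FPP} J. D. Finley, J. F. Pleba\'nski, M. Przanowski, An
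iterative approach to twisting and diverging, type-$N$, vacuum Einstein
equations: a (third-order) resolution of Stephani's `paradox',
\emph{Class. Quantum Grav.} {\bf 14} (1997), 489.
\bibitem{Gr} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.
\bibitem{Hauser} I. Hauser, Type-$N$ gravitational field with twist,
\emph{Phys. Rev. Lett.} {\bf 33} (1974), 1112.
\bibitem{HLN} C. D. Hill, J. Lewandowski, P. Nurowski, Einstein's
equations and the embedding of 3-dimensional CR manifolds,
\emph{Indiana Univ. Math. J.} {\bf 57} (2008), 3131; arXiv:0709.3660.
\bibitem{Ho} L. H\"ormander, Differential equations without solutions,
\emph{Math. Ann.} {\bf 140} (1960), 169.
\bibitem{Kerr} R. P. Kerr, Gravitational field of a spinning mass as an
example of algebraically special metrics, \emph{Phys. Rev. Lett.} {\bf 11} (1963), 237.
\bibitem{Kohn} J. J. Kohn, Hypoellipticity and loss of derivatives,
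\emph{Ann. of Math.} {\bf 162} (2005), 943.
\bibitem{Lewy} H. Lewy, An example of a smooth linear partial
differential equation without solution, \emph{Ann. of Math.} {\bf 66} (1957), 155.
\bibitem{Mac} P. MacAlevey, Approximate solutions of Einstein's vacuum
field equations in the type $N$, twisting and diverging case,
\emph{Class. Quantum Grav.} {\bf 16} (1999), 2259.
\bibitem{Mason} L. J. Mason, The asymptotic structure of algebraically
special spacetimes, \emph{Class. Quantum Grav.} {\bf 15} (1998), 1019.
\bibitem{Nu} P. Nurowski, Twisting type $N$ vacuums with cosmological
constant, \emph{J. Geom. Phys.} {\bf 58} (2008), 615.
\bibitem{RT} I. Robinson, A. Trautman, Some spherical gravitational waves
in general relativity, \emph{Proc. Roy. Soc. London A} {\bf 265} (1962), 463.
\bibitem{SR} X. Saint Raymond, A simple Nash--Moser implicit function
theorem, \emph{Enseign. Math.} {\bf 35} (1989), 217.
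\bibitem{So} P. Sommers, Type $N$ vacuum space-times as special functions
on $\bbC^2$, \emph{Gen. Rel. Grav.} {\bf 8} (1977), 855.
\bibitem{Stein} E. M. Stein, An example on the Heisenberg group related
to the Lewy operator, \emph{Invent. Math.} {\bf 69} (1982), 209.
\bibitem{Ste} H. Stephani, A note on the solutions of the diverging,
twisting type $N$, vacuum field equations,
\emph{Class. Quantum Grav.} {\bf 10} (1993), 2187.
\bibitem{ES} H. Stephani, D. Kramer, M. MacCallum, C. Hoenselaers,
E. Herlt, \emph{Exact Solutions of Einstein's Field Equations}, 2nd ed.,
Cambridge University Press, 2003.
\bibitem{TC} A. Taghavi-Chabert, Perturbations of Fefferman spaces over
CR three-manifolds, arXiv:2303.07328.
\bibitem{ZF} X. Zhang, D. Finley, Lower-order ODEs to determine new
twisting type $N$ Einstein spaces via CR geometry, arXiv:1112.5481.
\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, American
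Mathematical Society, 2012.
\end{thebibliography}
\end{document}
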